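\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{mtheorem}{Main Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\setlist[enumerate]{label=(\alph*),itemsep=1pt}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\tilde{\mathcal{O}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ed}{\delta_E}
\newcommand{\edl}[2]{\delta_E(#1,{}^*\!#2^*)}
\newcommand{\Occ}{\mathrm{Occ}^E}
\newcommand{\AG}{\mathsf{AG}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\scx}{\operatorname{sc}}
\newcommand{\co}[2]{[#1\,..\,#2)}
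\newcommand{\cc}[2]{[#1\,..\,#2]}
\newcommand{\vx}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\title{Pattern Matching with Edits in Truly Subcubic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\textsc{Pattern Matching with Edits} asks for all positions of a length-$n$ text at which
a substring within edit distance $k$ of a length-$m$ pattern begins.
Cole and Hariharan [SODA'98] solved it in $\Oh(n+n/m\cdot k^4)$ time and expected the
right exponent of $k$ to be $3$. Kociumaka [2026] recently reached that exponent.
The encodings of Kociumaka, Nogler, and Wellnitz [STOC'24; 2026] show that the size of the
answer is no obstacle to going further. Still, no subcubic algorithm was known, even for
aperiodic patterns.

We give a deterministic algorithm that runs in $\Ot(n+n/m\cdot k^{3-\eps})$ time for an
absolute constant $\eps>0$. It stores each row of the dynamic-programming table by its
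local minima. We show that rows keep many local minima only where the strings are close to
having a very short period, and that many edits can then be processed at once.
\end{abstract}

\tableofcontents

\section{Introduction}

An instance of \textsc{Pattern Matching with Edits} (PMWE)~\cite{Sel80} consists of a text
$T$ of length $n$, a pattern $P$ of length $m$, and a threshold $k$. Writing $\ed$ for the
edit distance, the required output is
\[
 \Occ_k(P,T)=\{i : \ed(P,T\co{i}{j})\le k\text{ for some }j\ge i\}.
\]
Landau and Vishkin~\cite{LV89} solved the problem in $\Oh(nk)$ time. For small $k$,
progress is measured by the exponent $c$ in running times of the form
$\Ot(n+n/m\cdot k^c)$. Cole and Hariharan~\cite{CH02} obtained $c=4$. They conjectured that
$c=3$ is achievable and believed it to be the right exponent. Charalampopoulos, Kociumaka,
and Wellnitz described the structure of the occurrences~\cite{CKW20} and then obtained
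$c=3.5$~\cite{CKW22}. Kociumaka~\cite{Koc26} has now reached $c=3$, with running time
$\Oh(n+n/m\cdot k^3\log^2k)$. The Orthogonal Vectors Hypothesis rules out
$c<2$~\cite{BI18,CKW22}.

Kociumaka, Nogler, and Wellnitz~\cite{KNW24,KNW26} studied the communication complexity of
PMWE, and they name this gap as a central open question~\cite{KNW26}. They proved that the
answer can be encoded in $\Oh(n/m\cdot k\log m)$ bits. Hence, the $\Oh(n/m\cdot k^3)$
arithmetic progressions returned in~\cite{CKW20,CKW22,Koc26} are not an inherent
bottleneck. The cubic bound has a second source, however. An aperiodic pattern may have
$\Theta(k)$ candidate locations in a text of length $\Oh(m)$, and verifying one location is
an edit distance computation, which conditionally requires $k^{2-o(1)}$ time. Whether any
$c<3$ is possible is left open in~\cite{Koc26}, which notes that this is unknown even for
aperiodic patterns.

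\subparagraph*{Our Results.}
We show that the exponent of PMWE is strictly below $3$.

\begin{mtheorem}\label{thm:main}
There is an absolute constant $\eps>0$ and a deterministic algorithm that, given a text $T$
of length $n$, a pattern $P$ of length $m$, and an integer $k$ with $n\ge m\ge k>0$,
computes $\Occ_k(P,T)$ in $\Ot(n+n/m\cdot k^{3-\eps})$ time.
\end{mtheorem}

In particular, PMWE takes near-linear time for $k\le m^{1/3+\eps/9}$, whereas this was
previously known only for $k=\Ot(m^{1/3})$.

\begin{remark}
Our proof yields a very small $\eps$, and we do not compute it. We do not reach the lower
bound $c=2$. Moreover, unlike the algorithms of~\cite{CKW20,CKW22,Koc26}, ours needs its
$\Ot(n)$ term for more than an index of the strings, so it does not give a subcubic bound
in the \texttt{PILLAR} model.
\end{remark}

\subparagraph*{Our Techniques.}
Consider a band of $\Oh(k)$ diagonals of the dynamic-programming table. Neighboring entries
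differ by at most one, so a row is determined by its local minima, which we call
\emph{valleys}. A precomputed Monge matrix can be applied to a row in time proportional to
the number of valleys. Our main observation is that a band cannot keep close to $k$ valleys
unless the strings are locally close to having a very short period. In that situation, the
deviations of $P$ and $T$ from the period commute outside of a few points, and we process
many of them at once. Two more ideas are needed. First, composing five alignments shows
that the parts of the strings that are hard to verify are jointly compressible. Second, for
periodic patterns, nearby shifts share one product of matrices up to a few shortcuts.

We build on several known tools. Distance matrices are stored and multiplied as
in~\cite{Tis15,GK25,GGK25}. Precomputing them for pairs of grammar symbols
follows~\cite{HLLW13,GKLS22}, and precomputing them for the pattern against itself
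follows~\cite{CKW25}. That cheap alignments meet in incompressible regions is due
to~\cite{CKW23}, and the principle that only a compressible part of an instance matters is
due to~\cite{KNW24,KNW26}. Our zones and loads adapt the locked fragments and the marking
of~\cite{CH02,CKW20,CKW22,Koc26}; the term \emph{rail} is from~\cite{Koc26}.

\section{Preliminaries}

\subsubsection*{Strings}
We write $\cc{i}{j}$ and $\co{i}{j}$ for closed and half-open integer intervals, and
$X\co{i}{j}$ for a fragment of a string $X$. For a non-empty string $R$, the bi-infinite
string $R^\Z$ is given by $R^\Z[i]=R[i\bmod|R|]$. We call $R$ \emph{primitive} if it is not
a power of a shorter string. In that case, two length-$|R|$ fragments of $R^\Z$ are equal
only if their positions are congruent modulo $|R|$.

\subsubsection*{Edit Distance and Alignments}
The \emph{alignment graph} $\AG(X,Y)$ is an undirected grid with a vertex $(x,y)$ in each
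\emph{row} $x$ and \emph{column} $y$. Horizontal and vertical edges cost $1$. The edge
between $(x,y)$ and $(x+1,y+1)$ costs $0$ if $X[x]=Y[y]$ and $1$ otherwise. We pad $Y$ with
a dummy letter whenever more columns are needed. The vertex $\vx{x}{i}=(x,x+i)$ lies on
\emph{diagonal}~$i$.

An \emph{alignment} is a path along which both coordinates are non-decreasing, and its
\emph{edits} are its edges of cost $1$. It is \emph{optimal} if it is a shortest path. For
$x\le x'$, the distance between $(x,y)$ and $(x',y')$ is $\ed(X\co{x}{x'},Y\co{y}{y'})$ if
$y\le y'$. It is always at least the difference of the two diagonals, with equality if
$y>y'$.

A \emph{profile} is a $1$-Lipschitz integer function on consecutive diagonals, and a
\emph{cone} is a profile $j\mapsto a+|j-i|$. The \emph{extension} of a profile $h$ on row
$x_0$ to the later rows is
\[
 D(v)=\min\nolimits_i\big(h(i)+\dist(\vx{x_0}{i},v)\big).
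\]
This is the usual dynamic-programming table. The minimum is attained by an optimal
alignment, and $D$ is non-decreasing along each diagonal~\cite{Ukk85}.

\subsubsection*{Pattern Matching with Edits}
A \emph{$k$-error occurrence} of $P$ is a fragment of $T$ within edit distance $k$ of $P$.
We write $\edl{X}{R}$ for the minimum edit distance between $X$ and a substring of $R^\Z$.
We say that $X$ \emph{has $s$ defects} with respect to $R$ if it is equipped with a
\emph{reference alignment} of cost $s$ onto a fragment of $R^\Z$. The \emph{defects} are
the edits of this alignment, and positions of $R^\Z$ are \emph{reference positions}.

\begin{definition}[Compare {\cite{CKW22}}]
A \emph{periodic instance} is a tuple $(P,T,k,d,Q)$ such that $d\ge\max(1,2k)$,
$m-k\le n<\frac32m+k$, the string $Q$ is primitive of length $q\le m/8d$, and $P$ and $T$
have at most $d$ and $3d$ defects with respect to $Q$, respectively.
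\end{definition}

\subsubsection*{Conventions}
We work in the word RAM, and $\Ot$ hides factors polylogarithmic in $n$. The letter $C$
denotes a sufficiently large constant, and $\poly$ denotes a polynomial whose degree is an
absolute constant. We omit immaterial rounding.

After $\Ot(n)$-time preprocessing, the \texttt{PILLAR} operations of~\cite{CKW20} take
$\Ot(1)$ time. So does an \emph{interval LCP query}, which finds the longest prefix of a
given suffix that occurs at some position of a given interval~\cite{KKLL14}. The
Landau--Vishkin algorithm~\cite{LV89} then computes, within $b$ diagonals, all values of an
extension up to $\min h+e$ in $\Ot(b(e+1))$ time.

\section{Upper Bound: Proof Overview}

Splitting the text into overlapping blocks lets us assume $n\le\frac54m$, and the
Landau--Vishkin algorithm lets us assume $k\le m/C$. We make both assumptions in this
section. It is convenient to compute the \emph{ends} of occurrences; reversing the strings
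turns them into starts.

\subsection{Recap: The Origin of the Cubic Bound}

By~\cite{CKW20}, either the occurrences start in $\Oh(k)$ intervals of length $k$, or the
instance is essentially periodic. The algorithm given there finds these intervals by
solving smaller periodic instances exactly. In Section~\ref{sec:zones}, we avoid that step.

\begin{lemma}\label{lem:filter}
After the preprocessing, $\Ot(k^2)$ time suffices to compute either $\Oh(k)$ intervals of
length $k$ that cover $\Occ_k(P,T)$, or a periodic instance $(P,T',k,8k,Q)$, where $T'$ is
a fragment of $T$ in which the same positions start $k$-error occurrences.
\end{lemma}

In the first case, there are $\Oh(k)$ bands, and each costs $\Oh(k^2)$ time to verify. In
the second case, there may be many more bands. However, a defect of $P$ meets a defect of
$T$ only $\Oh(k^2)$ times, and each meeting costs $\Ot(k)$ time in~\cite{Koc26}. In both
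cases, we face $\Oh(k^2)$ events and want to pay $k^{1-\Omega(1)}$ for each of them.

\subsection{Toward a Subcubic Algorithm}

\begin{lemma}\label{lem:few}
There is a constant $\eps_1>0$ with the following property. Let $S$ be a union of at most
$k^{1+\eps_1}$ intervals of the form $\co{ak}{(a+1)k}$. In $\Ot(n+k^{3-\eps_1})$ time, we
can compute $\min_{y\in S}\ed(P,T\co{y}{y'})$ for all $y'$ for which this value is at most
$k$.
\end{lemma}

We prove Lemma~\ref{lem:few} in two steps. For compressible strings, we cross a band in
$\Oh(k)$ steps with precomputed matrices. The table grows by only $\Oh(k)$ along each
diagonal, so it grows little during a typical batch of steps. Many valleys then force many
cheap alignments through the batch, and these force a short approximate period
(Section~\ref{sec:compr}). For general strings, we find a rough alignment in each band.
Where it is cheap, the optimal alignments stay in a narrow corridor. The remaining parts of
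all bands together are compressible (Section~\ref{sec:few}).

\begin{lemma}\label{lem:periodic}
There is a constant $\eps_2>0$ such that the ends of all $k$-error occurrences in a
periodic instance with $d=8k$ can be computed in $\Ot(n+d^{3-\eps_2})$ time.
\end{lemma}

Here, we pass the bands with many meetings to Lemma~\ref{lem:few}. The treatment of the
other bands depends on $q$. For short periods, we compute shortest paths among the meeting
points (Section~\ref{sec:short}). For medium periods, there are few valleys per period
(Section~\ref{sec:medium}). For long periods, either there are few valleys, or $Q$ itself
is close to having a very short period, in which case nearby bands share almost all of
their work (Section~\ref{sec:long}).

\appendix

\section{Additional Preliminaries}

\subsubsection*{Monge Matrices}
A matrix $M$ is \emph{Monge} if $M[i,j]+M[i+1,j+1]\le M[i,j+1]+M[i+1,j]$ for all $i,j$. Its
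\emph{core} lists the positions where this inequality is strict, with the differences.
Distances between two arcs of the outer face of a planar graph form a Monge matrix. All
products and convolutions below are $(\min,+)$, and products preserve the Monge property. A
vector is multiplied by a Monge matrix with linearly many entry queries using the SMAWK
algorithm~\cite{SMAWK}.

\begin{fact}[\cite{Tis15,GK25,GGK25,KMNS17}]\label{fct:monge}
Consider integer Monge matrices with $\Oh(w)$ rows and columns, in each of which the
entries differ by $\Oh(w)$. Such a matrix is determined by its first row, its first column,
and its core, which has size $\Oh(w)$. In this representation, a product takes $\Ot(w)$
time. After $\Ot(w)$-time preprocessing, we can query an entry, or the minimum over an
interval of a row or column, in $\Ot(1)$ time.
\end{fact}

We call a matrix prepared in this way \emph{stored}. The sum over an interval of a row or
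column is also available in $\Ot(1)$ time, as it reduces to weighted orthogonal range sums
over the core. Moreover, four entries tell whether a rectangle contains a core element, so
recursive halving finds the core with $\Ot(w)$ entry queries.

\subsubsection*{Compression}
For a family $\mathcal F$ of strings, let $\scx(\mathcal F)$ be the maximum over $\ell$ of
the number of distinct length-$\ell$ substrings in $\mathcal F$ divided by $\ell$. This
measure is subadditive. It grows by $\Oh(e)$ if we add a concatenation of $e$ parts, each a
letter or a substring of a member. A \emph{grammar} is a straight-line program of depth
$\Oh(\log n)$.

\begin{fact}[\cite{RRRS13,Ryt03}]\label{fct:grammar}
Given a string $X$ of length $\Oh(n)$, a grammar for $X$ with $\Ot(\scx(\{X\}))$ symbols
can be built in $\Ot(n)$ time.
\end{fact}

\subsubsection*{The Structure of the Pattern}

\begin{fact}[{\cite[Section 6]{CKW20}}]\label{fct:analyze}
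In $\Ot(k^2)$ time, we can find in $P$ one of the following:
\begin{enumerate}
\item $2k$ disjoint \emph{breaks} of length $\lfloor m/8k\rfloor$, each with smallest period
above $m/128k$;
\item disjoint \emph{regions} $U_i$ of total length at least $\frac38m$, each with
$|U_i|\ge m/8k$ and with a primitive $Q_i$ such that $|Q_i|\le m/128k$ and
$\edl{U_i}{Q_i}=\lceil 8k|U_i|/m\rceil$; or
\item a primitive $Q$ with $|Q|\le m/128k$ and $\edl{P}{Q}<8k$.
\end{enumerate}
\end{fact}

\begin{fact}[{\cite[Section 6]{CKW20}}; see also \cite{CKW22}]\label{fct:relevant}
Suppose that $d\ge\max(1,2k)$, $n<\frac32m+k$, and $Q$ is primitive with $|Q|\le m/8d$ and
$\edl{P}{Q}\le d$. In $\Ot(d^2)$ time, we can either certify that $\Occ_k(P,T)$ is empty, or
construct a periodic instance $(P,T',k,d,Q)$, where $T'$ is a fragment of $T$ in which the
same positions start $k$-error occurrences.
\end{fact}

\section{Full Proof}

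We use a width $w$ and a parameter $\theta$ that is a small positive power of $w$. Its
exponent is chosen last, so that every $\poly(\theta)$ below is at most $\sqrt w$. The
Landau--Vishkin algorithm handles constant thresholds, so we may assume that $\theta$
exceeds any given constant.

\subsection{Propagating Valleys}\label{sec:engine}

A \emph{band} is an interval of at most $w$ diagonals. An \emph{input} for the band is a
non-negative profile on some row that exceeds $w$ outside the band. We write $D$ for its
extension, and we only need the values of $D$ that are at most $w$. By monotonicity, these
values and the alignments attaining them lie in the band. To find the $k$-error occurrences
that start in an interval $J$, we take $w\ge|J|+2k$ and the input
$i\mapsto w-k+\min_{j\in J}|i-j|$ on row $0$.

A \emph{cut} is a path of horizontal and vertical edges with one vertex on each diagonal of
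some interval. The restriction of $D$ to a cut is a profile. A \emph{valley} of a profile
$g$ is a position $i$ with $g(i)\le w$ and no smaller neighbor. The cones at the valleys
determine $\min(g,w+1)$. Conversely, the valleys of a lower envelope of cones are obtained
by discarding the dominated cones and those above $w$. We represent profiles by their
valleys.

\begin{lemma}\label{lem:median}
If an interval $I$ contains $V\ge1$ valleys of $g$, then its median valley $i$ satisfies
$V\le 2+2\,(g(e)+|i-e|-g(i))$ for each end $e$ of $I$.
\end{lemma}
\begin{proof}
Walk from $e$ to $i$. At least $V/2-1$ steps arrive at a valley, and these do not increase
$g$. Every other step increases $g$ by at most one.
\end{proof}

A \emph{transfer matrix} between two rows is a Monge matrix $M$, indexed by the band and
$1$-Lipschitz in both indices, such that $M[u,v]\ge\dist(u,v)$, with equality whenever an
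optimal alignment from $u$ to $v$ stays in the band. Transfer matrices are closed under
products and under narrowing the band.

A \emph{gate} is a stored transfer matrix, or the stored matrix of distances from the left
and top sides of a rectangle to its other two sides. A gate moves a cut forward, and
multiplying by it correctly updates all values of $D$ up to $w$. A \emph{program} for a
range of rows is a sequence of gates that moves the cut from the first row to the last.
A program of $\ell$ gates can be multiplied out to a transfer matrix in $\Ot(\ell w)$ time;
for this, we extend each rectangle by the rest of the cut, which preserves planarity. We
always prepare gates so that they can also be used backwards and for bands that are wider
by a constant factor.

\begin{lemma}\label{lem:sparse}
A gate can be applied in $\Ot(1+V+V')$ time, where $V$ and $V'$ are the numbers of valleys
before and after it.
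\end{lemma}
\begin{proof}
Restricting the profile to the diagonals of the gate $M$ adds at most two valleys. Since
$M$ is non-negative and $1$-Lipschitz, the new values up to $w$ are those of the lower
envelope of the functions $g(i)+M[i,\cdot]$ over the valleys $i$. The difference of any two
of these functions is monotone. Thus, a stack and binary searches split the diagonals into
$\Oh(V+1)$ intervals, on each of which one function is minimal.

Within such an interval, we query the minimum and stop if it exceeds $w$. Otherwise, we
report it, use binary search to remove the maximal stretch around it on which the function
equals its cone, and recurse on the two remaining sides. A removed stretch contains no
other valley. By maximality, every reported position is a valley of the function on the
interval, so all but two are valleys of the new profile. Finally, we add the valleys
outside of the gate and discard dominated cones.
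\end{proof}

\begin{lemma}\label{lem:programs}
Consider a grammar with $z$ symbols. Call a symbol \emph{short} if its length is at most
$w/\theta$, and let $L$ be the total length of the short symbols. Let $X$ and $Y$ be any
fragments of generated strings.
\begin{enumerate}
\item After $\Ot(zL)$-time preprocessing of the grammar, we can find a program of
$\Ot(\theta^2)$ gates for any range of $\Oh(w)$ rows of a band of $\AG(X,Y)$, in
$\Ot(\theta^2)$ time.
\item After $\Ot(zw\theta^2)$ more time, the same holds for any range of rows throughout
which some diagonal within $\Oh(w)$ of the band has cost zero.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For all short symbols $A,B$, we store the matrix of the rectangle $\AG(A,B)$. It is
obtained from the matrices of two smaller pairs in $\Ot(|A|+|B|)$ time. A fragment of
length $\Oh(w)$ is a concatenation of $\Ot(\theta)$ short symbols. Hence, the smallest
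rectangle containing the given part of the band splits into $\Ot(\theta^2)$ stored
rectangles, which we cross in row-major order.

(b) For each symbol $A$ longer than $2Cw$, we store a transfer matrix of $\AG(A,A)$ between
rows $Cw$ and $|A|-Cw$, on diagonals $\cc{-Cw}{Cw}$. It is the product of the matrices of
the long children of $A$ and of programs from (a) for the remaining $\Oh(w)$ rows. A given
range splits into $\Ot(1)$ symbols. We use the stored matrices for the long ones, and (a)
for the remaining $\Ot(w)$ rows.
\end{proof}

\subsection{Nearly Periodic Strings}\label{sec:near}

Fix a primitive string $R$, and set $p=|R|$ and $\lambda=10p^2$. We call $\AG(R^\Z,R^\Z)$
the \emph{pure graph}. Its \emph{rails} are the diagonals divisible by $p$; they have cost
zero.

\begin{lemma}\label{lem:rail}
In the pure graph, an alignment that avoids the rails has an edit in every $p$ consecutive
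rows. If it is optimal, it spans fewer than $\lambda/2-2$ rows and columns. Consequently,
$\dist(\vx{x}{i},\vx{x'}{j})=\min_{e\in p\Z}(|i-e|+|e-j|)$ whenever $x'-x\ge\lambda/2$.
\end{lemma}
\begin{proof}
The first claim is primitivity. An alignment avoiding the rails stays between two adjacent
ones, so $p\ge2$, and its numbers of rows and columns differ by less than $p$. If either
number is at least $5p^2-2$, the alignment costs at least $4p$, whereas a detour along a
rail costs at most $2p$. For the formula, each term is the cost of such a detour, and some
shortest path visits a rail.
\end{proof}

For a string $U$, phases $i,j\in\co{0}{p}$, and $a\in\Z$, let $f_U^{i,j}(a)$ be the
distance from $(0,i)$ to $(|U|,j+ap)$ in $\AG(U,R^\Z)$.

\begin{lemma}\label{lem:convex}
Each $f_U^{i,j}$ is convex, with integer slopes in $\cc{-p}{p}$. If $U'$ is obtained by
deleting $p$ consecutive letters from a defect-free part of $U$ of length $\lambda$, then
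$f^{i,j}_{U'}(a)=f^{i,j}_U(a+1)$. A string with $s$ defects can be preprocessed in
$\Ot(s+1)\poly(p)$ time so that the linear segments of these functions are available for
any fragment in $\Ot(\poly(p))$ time.
\end{lemma}
\begin{proof}
Write $M[y,y']$ for the distance from $(0,y)$ to $(|U|,y')$. This matrix is Monge,
$1$-Lipschitz, and invariant under adding $p$ to both indices. With $y=j+ap$, we get
\[
 f(a-1)+f(a+1)=M[i+p,y]+M[i,y+p]\ge M[i,y]+M[i+p,y+p]=2f(a).
\]
The second claim holds because the formula of Lemma~\ref{lem:rail} does not depend on
$x'-x$. Finally, $f^{i,j}_{UV}$ is the minimum over $l$ of the convolutions of $f_U^{i,l}$
and $f_V^{l,j}$, and every function has $\Oh(p)$ linear segments. So we can use repeated
squaring for defect-free parts and a balanced tree over the defects.
\end{proof}

\subsubsection*{Decoupling an Alignment}
Let $X$ and $Y$ have reference alignments, and let $\pi$ be an alignment in $\AG(X,Y)$.
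Merging the three alignments gives a sequence of tuples $(\xi,x,y,\upsilon)$ in which every
coordinate grows by $0$ or $1$ per step, $(x,y)$ follows $\pi$, and $\xi,\upsilon$ are
reference positions of $x,y$. The pairs $(\xi,\upsilon)$ form an alignment in the pure
graph, the \emph{shadow} of $\pi$. Each edit of the shadow comes from a distinct defect or
edit of $\pi$. We cut the sequence into \emph{pieces} wherever the shadow is on a rail.

Now assign each piece to one side, $X$ or $Y$, and concatenate the reference fragments of
the assigned sides. Since we cut on rails, the result $Z$ is a substring of $R^\Z$.
Consider a piece of cost $c$ with $e$ defects on its assigned side. That side is aligned
with its part of $Z$ by the reference alignment, at cost $e$. The other side is aligned
with it at cost at most $c+e$. We call this construction \emph{decoupling}.

A \emph{terminal} is a vertex whose row is within $\lambda$ of a defect of $X$ and whose
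column is within $\lambda$ of a defect of $Y$. A \emph{seam} of a string is a position that
has no defect within distance $\lambda$ and whose reference position is divisible by $p$.

\begin{lemma}\label{lem:terminal}
If $\pi$ is optimal, then every defect-free part of a piece spans fewer than $\lambda/2$
rows and columns. A piece with defects of both strings contains a terminal all of whose
neighbors are terminals.
\end{lemma}
\begin{proof}
A defect-free part coincides with its shadow, so Lemma~\ref{lem:rail} applies to its
interior. For the second claim, consider two consecutive defects that belong to different
strings.
\end{proof}

The next lemma expresses that the defects of $X$ and $Y$ commute away from the terminals.

\begin{lemma}\label{lem:window}
Consider a band between two seams $x<x'$ of $X$. Suppose that $p\le s$, that the fragments
of $X$ and $Y$ spanned by this part of the band have at most $s$ defects, and that we can
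find a program for any subrange of its rows in $\Ot(\poly(s))$ time. Let $y_0<\dots<y_\ell$
be seams of $Y$, where $\ell\le s$. Suppose that $y_0$ lies between $\lambda$ and $\Oh(w)$
columns to the right of the band on row $x$, and $y_\ell$ lies between $\lambda$ and
$\Oh(w)$ columns to the left of the band on row $x'$. Then we can construct
\begin{enumerate}
\item in $\Ot(w+\poly(s))$ time, a stored $1$-Lipschitz Monge matrix $M^*$ that depends
only on $X\co{x}{x'}$, on the spanned parts of $Y$ before $y_0$ and after $y_\ell$, and on
the \emph{multiset} of the strings $Y\co{y_{j-1}}{y_j}$; and
\item in $\Ot(\poly(s))$ time, a list of weighted \emph{shortcuts} from row $x$ to row $x'$.
\end{enumerate}
Neither $M^*$ nor a shortcut underestimates a distance. If an optimal alignment from row
$x$ to row $x'$ stays in the band and costs at most $w$, then its cost is attained by
$M^*$, or by a shortcut together with horizontal moves on the two rows.
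\end{lemma}
\begin{proof}
(a) For $a\ge0$, write $\kappa_U(a)=\ed(U,R^a)=f_U^{0,0}(a)$. Let $\kappa$ be the
convolution of the functions $\kappa_{Y\co{y_{j-1}}{y_j}}$, and let
$F(a)=\min_e(\kappa(e)+\kappa_{X\co{x}{x'}}(a+e))$. Both functions are convex, and $F$ is
$p$-Lipschitz. For columns $y$ on row $x$ and $y'$ on row $x'$, set
\[
 M^*[y,y']=\min_{0\le a,a'\le Cw/p}
 \big(\kappa_{Y\co{y}{y_0}}(a)+F(a+a')+\kappa_{Y\co{y_\ell}{y'}}(a')\big).
\]
This matrix is $1$-Lipschitz and depends only on the stated data. By the triangle
inequality through a power of $R$, it does not underestimate distances.

If we order $a$ decreasingly and $a'$ increasingly, $M^*$ is a product of three Monge
matrices. The middle one is Monge by convexity. The first lists distances from the left
side to the bottom side of a rectangle in $\AG(Y,R^\Z)$, and the last lists distances from
the top side to the right side of such a rectangle. By Lemma~\ref{lem:convex}, the
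functions $\kappa_{Y\co{y}{y_0}}$ and $\kappa_{Y\co{y_\ell}{y'}}$ are shifts of
$\Oh(s\lambda)$ functions. After computing these, we have $\Ot(1)$-time access to all three
matrices, and Fact~\ref{fct:monge} applies.

Suppose that an optimal alignment $\pi$ of cost at most $w$ visits no terminal. By
Lemma~\ref{lem:terminal}, no piece has defects of both strings. If the first piece has a
defect, then its first defect is within $\lambda/2$ rows of the seam $x$, so it belongs to
$Y$. Thus, the first piece has no defect of $X$, and the same holds for the last piece.
Likewise, a piece that touches a column $y_j$ has no defect of $Y$. Such a piece is neither
first nor last, as it would otherwise be defect-free and span $\lambda$ columns. We can
therefore assign every piece to a side without defects, with the first and last pieces
assigned to $X$ and the pieces touching some $y_j$ assigned to $Y$. Then $Z$ is a power of
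$R$, the seams $y_j$ split it into powers of $R$, and the two alignments with $Z$ cost at
most $\cost(\pi)$ in total. So $M^*$ attains $\cost(\pi)$.

(b) There are $\poly(s)$ terminals. For each terminal $u$ in this part of the band, we
propagate the cone at $u$ forwards to row $x'$ and backwards to row $x$. On every
intermediate cut, the distance from $u$ is $\Oh(s)$ on the diagonal of $u$, by the triangle
inequality through the pure graph. On the other diagonals, it is at least the difference of
diagonals. As in Lemma~\ref{lem:median}, there are thus $\Oh(s)$ valleys, so the
propagation takes $\Ot(\poly(s))$ time. We restrict the two final profiles to the band. For
each pair of their valleys, we create a shortcut whose weight is the sum of the two values.
These shortcuts account for all alignments through $u$.
\end{proof}

\begin{corollary}\label{cor:window}
Consider a range of rows that, after removing $\Oh(w)$ rows at each end, satisfies the
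assumptions of Lemma~\ref{lem:window} on $p$, the defects, and the programs, with
$s^3\le w/C$. If ranges of $\Oh(w)$ rows have programs of $\Ot(\theta^2)$ gates, then any
input can be moved across the range in $\Ot(w\theta^2+\poly(s))$ time.
\end{corollary}
\begin{proof}
Every $w$ consecutive positions contain a seam. We use programs for the first and last
$\Oh(w)$ rows, and Lemma~\ref{lem:window} with $\ell=1$ for what remains.
\end{proof}

\subsection{Zones and Candidate Positions}\label{sec:zones}

Fix a periodic instance and use Section~\ref{sec:near} with $R=Q$. After rotating $Q$ and
renumbering the positions of $T$, the reference of $P$ starts at $0$, and all positions are
within $3d$ of their reference positions. We continue $T$ periodically in both directions.
Let $\bar q$ be the least multiple of $q$ that is at least $2d$. We cut both strings into
\emph{frames}, where frame $a$ corresponds to the reference positions
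$\co{a\bar q}{(a+1)\bar q}$.

The shadow of a $k$-error occurrence spans at least $m-d\ge7dq$ rows and costs at most
$k+4d$, so it visits a rail. Hence, the occurrence starts in
$J_c=\cc{c\bar q-10d}{c\bar q+10d}$ for some integer $c$. We restrict $J_c$ to the
positions of $T$ and call the corresponding band, of width $w=\Theta(d)$, \emph{band $c$}.
There are $\Oh(n/d)$ bands. In band $c$, frame $a$ of $P$ \emph{faces} frame $a+c$ of $T$.
Fix a constant $C_0$ such that all columns within $Cw$ of the band in the rows of frame $a$
lie within $C_0$ frames of $a+c$. Set $C_1=400C_0$.

We add $d$ \emph{virtual} defects to the first frame of $P$, and $d$ more to its last
frame. For each string, take the union of all intervals of frame indices in $\Z$ that
contain at least one defect per $C_1$ frames. The maximal intervals of this union are the
\emph{zones}. By maximality, a zone has at least as many frames as defects. Each defect is
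at least $C_1-1$ frames inside its zone. A minimal subcover overlaps at most twice, so all
zones together have $\Oh(d)$ frames. We find them in $\Ot(d^2)$ time by trying all pairs of
defects.

In band $c$, identify the frames that face each other. A frame in no zone is \emph{clean},
and a maximal interval of non-clean frames is a \emph{chain}. A zone is \emph{loaded} if a
zone of the other string contains or is adjacent to its first or last frame. The
\emph{load} of the band is the total number of frames in loaded zones. Each zone is loaded
in $\Oh(d)$ bands. So the loads sum to $\Oh(d^2)$, and the non-zero loads can be computed
in $\Ot(d^2)$ time.

A zone that is not loaded is an entire chain, and all other zones in that chain are loaded.
Thus, every chain has a \emph{cheap side}: a string all of whose zones in the chain are
loaded. The total number of defects on the cheap sides is at most the load.

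\begin{lemma}\label{lem:long}
Let $\pi$ be an alignment of $P$ of cost at most $k$ that starts in $J_c$. Call a piece
\emph{long} if it traverses a whole clean frame of $P$.
\begin{enumerate}
\item A long piece that meets $\ell$ frames of $P$ costs at least $\ell/4$. These frames and
the part of $T$ in the piece contain at most $\ell/100$ defects, including virtual ones.
\item The load of band $c$ is at least $\edl{P}{Q}-\cost(\pi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) As the $\ell$ frames include a clean one, there are fewer than $\ell/C_1$ defects of
$P$ and fewer than $(\ell+2C_0)/C_1$ defects of $T$. The piece traverses at least
$\max(1,\ell-2)\ge\ell/3$ whole frames. Its shadow has an edit in each of them, since it
would otherwise follow a rail. So the piece costs at least $\ell/3-\ell/100\ge\ell/4$.

(b) Assign the long pieces to $P$; by (a), they have fewer defects than edits. Every other
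piece meets at most one chain, and all its defects belong to that chain. Assign it to the
cheap side. Decoupling shows that $\ed(P,Z)$ is at most $\cost(\pi)$ plus the load.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:filter}]
We apply Fact~\ref{fct:analyze}. In case (c), Fact~\ref{fct:relevant} finishes the proof.
Otherwise, give each break an allowance of $0$ errors, and each region $U_i$ an allowance
of $k_i=\lfloor4k|U_i|/m\rfloor$ errors. In a $k$-error occurrence, at most $k$ breaks, or
regions of total length less than $m/4$, exceed their allowances. So the parts within their
allowances have total length at least $m/16$.

For each part, we cover the starts of its occurrences within the allowance by $\Oh(k)$
intervals of length $\Oh(k)$. A break has $\Oh(k)$ exact occurrences, which are found with
$\Oh(k)$ \texttt{PILLAR} operations. For a region, set
$d_i=\lceil8k|U_i|/m\rceil\le16k|U_i|/m$, so that $d_i\ge2k_i$ and $|Q_i|\le|U_i|/8d_i$. We
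split $T$ into $\Oh(m/|U_i|)=\Oh(k/d_i)$ overlapping blocks and apply
Fact~\ref{fct:relevant} to each. By Lemma~\ref{lem:long}(b), only the $\Oh(d_i)$ bands of
load at least $d_i/2$ contain occurrences. Over all regions, this takes
$\Ot(k\sum_id_i)=\Ot(k^2)$ time.

Each part now votes, with weight equal to its length, for the $\Oh(k)$ intervals
$\co{ak}{(a+1)k}$ in which a corresponding occurrence of $P$ could start. We return the
$\Oh(k)$ intervals that collect weight at least $m/16$.
\end{proof}

\begin{corollary}\label{cor:test}
Let $|X|\le|Y|\le\min(\frac54|X|,|X|+\Oh(w))$ and $t\le\min(w,|X|/C)$. In $\Ot(t^2)$ time,
we can reach one of two outcomes.
\begin{description}
\item[Sparse.] All alignments of cost at most $t$ of $X$ onto fragments of $Y$ stay within
a union of $\Oh(t+w/t^3)$ intervals of $t$ diagonals.
\item[Periodic.] We obtain a primitive $R$ with $|R|\le t^3$ such that $X$, and $Y$ without
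$\Oh(w)$ letters at each end, have $\Oh(t)$ defects with respect to $R$.
\end{description}
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:filter} with threshold $t$. If it returns a periodic instance with
period longer than $t^3$, then only $\Oh(1+w/t^3)$ of the intervals $J_c$ contain possible
starts, and the outcome is sparse. The other cases are immediate.
\end{proof}

\subsection{Compressible Strings}\label{sec:compr}

A \emph{guide} for a band is an alignment from its first row to its last row that costs at
most $w$ and stays within $\Oh(w)$ diagonals of the band.

\begin{lemma}\label{lem:compr}
A grammar with $z$ symbols can be preprocessed in $\Ot(z^2w/\theta+zw\theta^2)$ time so
that the following holds. Let $X$ and $Y$ be fragments of $P$ and $T$ that are also given
as fragments of the generated string. Given a band of $\AG(X,Y)$, an input on its first
row, and a guide, we can compute the valleys on its last row in $\Ot(w^2/\theta)$ time.
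\end{lemma}
\begin{proof}
We use Lemma~\ref{lem:programs}, which settles the case $|X|=\Oh(w)$. Otherwise, we split
the rows into $\Oh(w)$ \emph{steps} of at least $Cw$ rows, each of which has $\Oh(w)$ rows
or contains no edit of the guide. Every step has a program of $\Ot(\theta^2)$ gates. We
group the steps into $\Oh(w/b)$ \emph{batches} of at most $b=\theta^3$ steps. For each
batch, we apply Corollary~\ref{cor:test} with $t=\theta^9$ to the fragments that it spans.

If the outcome is periodic, we use Corollary~\ref{cor:window}. Over all batches, this takes
$\Ot(w/b\cdot w\theta^2)=\Ot(w^2/\theta)$ time.

If the outcome is sparse, we run the programs using Lemma~\ref{lem:sparse}. Let $x$ and
$x'$ be the first and last row of the batch. Set $\bar D=\min(D,3w)$ and
\[
 \phi(i)=\bar D\vx{x'}{i}-\bar D\vx{x}{i}\ge0,\qquad\Phi=\sum\nolimits_i\phi(i),
\]
where $i$ ranges over the band. We claim that every cut between these rows has
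\begin{equation}\label{eq:valleys}
 \Oh\big(t^2+w/t+\sqrt{w\Phi/t}\big)
\end{equation}
valleys. Let $g$ be the profile of the cut, so that $D\vx{x}{i}\le g(i)\le D\vx{x'}{i}$.
Split the band into intervals of $t/2$ diagonals. Those that meet the union from
Corollary~\ref{cor:test} have $\Oh(t^2+w/t^2)$ diagonals in total. Let $I$ be any other
interval that contains a valley, and let $f=\max_I\phi$.

Suppose that $f<|I|$. Then $D<3w$ on $I$ throughout the batch, so $\bar D=D$ there. Let $i$
be the median valley of $I$, and consider an alignment attaining $D\vx{x'}{i}$. If it
stayed inside $I$ during the batch, it would cost at most $f+|I|\le t$ there, contrary to
the choice of $I$. So it visits an end $e$ of $I$ during the batch, and
\[
 g(i)\ge D\vx{x'}{i}-f\ge D\vx{x}{e}+|i-e|-f\ge g(e)+|i-e|-2f.
\]
By Lemma~\ref{lem:median}, $I$ contains at most $4f+2$ valleys.

Whether or not $f<|I|$, the interval thus contains $\Oh(1+\min(f,|I|))$ valleys. Since
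$\phi$ is $2$-Lipschitz, $\sum_{i\in I}\phi(i)=\Omega(\min(f,|I|)^2)$. The Cauchy--Schwarz
inequality now gives~\eqref{eq:valleys}.

The values $\Phi$ of all batches sum to at most $3w^2$. Applying the Cauchy--Schwarz
inequality again, the sparse batches take total time
\[
 \Ot\Big(b\theta^2\cdot\Big(\frac wb\Big(t^2+\frac wt\Big)+\frac{w^2}{\sqrt{bt}}\Big)\Big)
 =\Ot(w^2/\theta).\qedhere
\]
\end{proof}

\subsection{Verifying Few Bands}\label{sec:few}

We now prove Lemma~\ref{lem:few}. Set $\theta=k^{\eps_1}$ and $w=Ck\theta^2$. Each given
interval $\co{c}{c+k}$ defines a band of $\Oh(k)$ diagonals, which we call $c$. We discard
the bands with $c>n-m+k$. At most $k\theta$ bands remain.

\subsubsection*{Guides and Pivots}
We run the Landau--Vishkin algorithm on wide diagonals, as in~\cite{KS20}. Split a band
into sets of $\theta^2$ consecutive diagonals. For $e\le k$ and each set $j$, let $F_e(j)$
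be the furthest row reached by matches along one diagonal of the set. We start from row $0$
if $e=0$, and from row $\min(m,1+\max_{|j'-j|\le1}F_{e-1}(j'))$ otherwise. Each value takes
one interval LCP query, so all bands take $\Ot(k^3/\theta)$ time.

By induction, an alignment in the band that has cost at most $e$ and ends in set $j$ ends
no later than row $F_e(j)$. So we can discard the band unless some $F_k(j)$ equals $m$. In
that case, we have $k+1$ runs of matches connected by jumps over $\Oh(\theta^2)$ diagonals.
Replacing the column by its running maximum turns this walk into a guide, which stays
within $\Oh(k)$ diagonals of $c$.

We split the remaining bands into $\Oh(\theta^2)$ \emph{classes}, within each of which
bands are at least $Cw$ apart. The first $\gamma=k/\theta^3$ and the last $\gamma$ bands of
a class are its \emph{low} and \emph{high pivots}. We verify all pivots with the
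Landau--Vishkin algorithm in $\Ot(k^3/\theta)$ total time. The other bands are
\emph{inner}.

\subsubsection*{Easy Chunks}
Using interval LCP queries, we parse $P$ from left to right into \emph{phrases}. Each phrase
is the shortest prefix of the remaining suffix that does not also occur at one of the
previous $w$ positions; the last one may be incomplete. We group the phrases into
\emph{chunks} of $w$ phrases. The \emph{window} $W_j$ is the interval of positions covered
by chunks $j-2,\dots,j+2$. Every substring of $P[W_j]$ has an occurrence there that starts
in the first $w$ positions or contains the last letter of a phrase. Hence,
$\scx(\{P[W_j]\})=\Oh(w)$.

Fix an inner band $c$, and set $\tau_1=k/\theta^4$ and $\tau_2=k/\theta^8$. The first three
and the last three chunks are \emph{hard}. Any other chunk $j$ is \emph{easy} if the guide
costs at most $\tau_1$ within $W_j$. If it costs more, which happens for
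$\Oh(w/\tau_1)=\Oh(\theta^6)$ chunks, we spend $\Ot(k\tau_2)$ time searching for an
alignment of $P[W_j]$ of cost at most $\tau_2$ within $\Oh(k)$ diagonals of $c$. The chunk
is easy if we find one, and hard otherwise. Thus, each easy chunk has an alignment $\pi_j$
of $P[W_j]$ of cost $e_j\le\tau_1$, and $\sum_je_j=\Oh(w)$.

\begin{claim}\label{clm:meet}
Every optimal alignment $\pi$ of $P$ of cost at most $k$ in band $c$ crosses an easy chunk
$j$ at cost at most $e_j$, within $2e_j$ diagonals of the start of $\pi_j$.
\end{claim}
\begin{proof}
By optimality, it suffices to show that $\pi$ and $\pi_j$ share a vertex in chunk $j-1$ and
in chunk $j+1$. Suppose that they are disjoint in one of these chunks. Then one of them is
strictly to the left of the other there. If the left one matches a phrase exactly to a
fragment of $T$, and the right one matches that fragment exactly, then the phrase also
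occurs between $1$ and $\Oh(k)\le w$ positions earlier in $P$. This is impossible. So each
of the $w$ phrases accounts for a distinct edit, although the two alignments have at most
$2k<w$ edits.
\end{proof}

We process the chunks of the band in order. We maintain a profile that never underestimates
$D$ and is exact along all optimal alignments that attain the required output. By
Claim~\ref{clm:meet}, an easy chunk is crossed by the Landau--Vishkin algorithm on
$\Oh(e_j+1)$ diagonals and values. Including the searches above, the easy chunks take
$\Ot(m/w+k^2/\theta^2)$ time per band.

\subsubsection*{Hard Chunks}
Let $\mathcal F$ consist of the fragments of $P$ and $T$ spanned by the inner bands in
their hard chunks.

\begin{claim}\label{clm:compressible}
We have $\scx(\mathcal F)\le k\poly(\theta)$.
\end{claim}
\begin{proof}
It suffices to consider one class that has inner bands. Let $\Delta\ge Cw$ be the smallest
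distance between two of its bands.

Suppose first that some chunk is longer than $2\Delta$. Composing the guides of two bands
at distance $\Delta$ aligns a prefix of $P$ with a suffix of $P$ at cost at most $2w$,
shifting all positions by $\Delta\pm\Oh(k)$. A fragment that is disjoint from the chunk and
avoids these edits can be shifted toward the chunk without jumping over it. So every
substring of $P$ has an occurrence that lies in the chunk, crosses one of its ends, or
contains an edit. Hence, $\scx(\{P\})=\Oh(w)$. The guides of the first and the last band
cover the relevant part of $T$, and the claim follows.

From now on, all windows have length at most $10\Delta$. This is at most $m/10$, because
more than $2\gamma$ bands fit into $0.3m$ positions. The guide of band $c$ turns a fragment
of $P$ into a fragment of $T$ shifted by $c\pm\Oh(k)$, and vice versa. Let $W$ be an
interval of length $\Oh(\Delta)$ and let $c$ be an inner band. If the midpoint of $W$ is in
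the left half of $P$, choose a high pivot $c_1$ and a low pivot $c_2$ independently and
uniformly at random. Otherwise, exchange high and low. Consider the following five steps,
each labeled with the guide that it uses; all endpoints are meant up to $\Oh(k)$.
\begin{multline*}
 P[W]\xrightarrow{c_1}T[W+c_1]\xrightarrow{c_2}P[W+c_1-c_2]
 \xrightarrow{c}T[W+c_1-c_2+c]\\
 \xrightarrow{c_1}P[W+c-c_2]\xrightarrow{c_2}T[W+c].
\end{multline*}
The two intermediate fragments of $P$ are at distance at least $w$ from its ends. So steps
2--5 are always defined, and step 1 is defined if $W$ lies within $P$. The translates of
$W$ by the bands of a class overlap $\Oh(1)$ times. In steps 2 and 3, the guide does not
depend on $c_1$ while the location does. In step 4, the same holds with $c_2$. Therefore,
steps 2--4 have expected cost $\Oh(w/\gamma)=\Oh(\theta^5)$. We draw three conclusions.

\emph{(i) For a fixed window $W$, the fragments $T[W+c]$ over all inner $c$, extended by
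$\Oh(k)$ letters, have $\scx\le k\poly(\theta)$.} For fixed $c_2$, step 5 costs $\Oh(w)$ in
total over all $c$. So for some choice of pivots, steps 2--5 cost $k\poly(\theta)$ in
total. They relate all these fragments to substrings of the $\Oh(k)$-neighborhood of
$T[W+c_1]$. That neighborhood is within $\Oh(w)$ edits of $P[W]$, so it has $\scx=\Oh(w)$.

\emph{(ii) For a fixed interval $W'=W_j+c'$, extended by $\Oh(k)$, the fragments $P[W'-c]$
over all inner $c$ have $\scx\le k\poly(\theta)$.} The string $T[W']$ has $\scx=\Oh(w)$,
and hence so does its image under any guide. This handles the $\Oh(1)$ intervals $W'-c$
that overlap an end of $P$. For the others, we use steps 1--4 with $W=W'-c$, separately for
the two halves of $P$. For fixed $c_1$, step 1 costs $\Oh(w)$ in total. These steps relate
all fragments to the neighborhood of $P[W'-c_2]$.

\emph{(iii) It suffices to apply (i) and (ii) $\poly(\theta)$ times.} The six extreme
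chunks are covered by (i). Let $j$ be another hard chunk of band $c$. The five steps for
$W=W_j$ give an alignment of the kind that we searched for, so they always cost more than
$\tau_2$. Thus, step 1 or step 5 has expected cost at least $\tau_2/3$. Give each edit in
the guide of a pivot mass $1/\gamma$, for a total mass of at most $2w$. Then mass at least
$\tau_2/3$ lies within $\Oh(k)$ rows of $W_j$ or within $\Oh(k)$ columns of $W_j+c$.

The first case holds for $\Oh(w/\tau_2)$ windows, to which we apply (i). In the second
case, take a minimal subfamily of the extended intervals $W_j+c$ with the same union. Its
members overlap at most twice, so there are $\Oh(w/\tau_2)$ of them, and we apply (ii) to
each. Every one of the $\Oh(k\theta^7)$ fragments in $\mathcal F$ is now a concatenation of
$\poly(\theta)$ substrings of the strings considered so far.
\end{proof}

We mark all positions of $P$ and $T$ covered by $\mathcal F$ and concatenate the maximal
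marked fragments. The result has length $\Oh(n)$ and $\scx\le k\poly(\theta)$.
Fact~\ref{fct:grammar} gives a grammar for it with $z=\Ot(k)\poly(\theta)$ symbols. We
cross the $\Oh(k\theta^7)$ hard chunks using Lemma~\ref{lem:compr} with the parameter
$\theta^C$ in place of $\theta$. For a sufficiently large constant $C$ and then a
sufficiently small $\eps_1$, this takes $\Ot(k^3/\theta)$ time. This proves
Lemma~\ref{lem:few}.\qed

\subsection{Short Periods}\label{sec:short}

It remains to prove Lemma~\ref{lem:periodic}. We use the frames and bands of
Section~\ref{sec:zones}, so $w=\Theta(d)$ again, and we set $\theta=d^{\eps_2}$. If
$\eps_2$ is small compared to $\eps_1$, then Lemma~\ref{lem:few} with threshold $d$ handles
any $d\poly(\theta)$ bands in $\Ot(n+d^3/\theta)$ time. We call the bands handled in this
way \emph{heavy}, and the others \emph{light}. We can afford $\Ot(w)$ time for every band,
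plus $\Ot(n+d^3/\theta)$ time overall.

Suppose first that $q\le\theta^3$. There are $\Oh(d^2q^4)$ terminals, and each lies in
$\Oh(1)$ bands. A band is heavy if it has more than $d/\theta^C$ terminals. It is also
heavy if $T$ has a defect within $w$ columns of the band on row $0$ or on row $m$; there
are $\Oh(d)$ such bands.

For $u=(x,y)$ and $v=(x',y')$ with $x\le x'$ and $y\le y'$, define
\[
 \tilde d(u,v)=\min_{i,j\in\co{0}{q}}\ \min_{a\,:\,j+aq\ge i}
 \big(f^{i,j}_{P\co{x}{x'}}(a)+f^{i,j}_{T\co{y}{y'}}(a)\big).
\]
This is the cheapest way to align the two fragments through a substring of $Q^\Z$, so
$\tilde d\ge\dist$. By Lemma~\ref{lem:convex}, one value takes $\Ot(\poly(q))$ time.

Cut an optimal alignment in a light band at its terminals. By Lemma~\ref{lem:terminal},
each part is a single edge between terminals or has no piece with defects of both strings.
In the latter case, decoupling shows that its cost equals $\tilde d$. So it suffices to
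compute shortest paths in an acyclic graph on the $N$ terminals of the band, with the
original edges and with arcs of weight $\tilde d$.

It remains to attach rows $0$ and $m$. The text has no defects near them. By
Lemma~\ref{lem:convex}, moving $y$ on row $0$ or $y'$ on row $m$ by $q$ only shifts
$f^{i,j}_{T\co{y}{y'}}$. Thus, for fixed $i,j$ and fixed residues of $y$ and $y'$, the
inner minimum is a convex function of $(y'-y)/q$ with $\Oh(q)$ linear segments. Minimizing
over $y\in J_c$ takes $\Ot(\poly(q))$ time and leaves a convex function of $y'$. This gives
the distance from $J_c$ to every terminal. It also describes the ends reached within cost
$k$, from each terminal or directly from $J_c$, as $\poly(q)$ arithmetic progressions with
difference $q$.

A band takes $\Ot((N+1)^2\poly(q))$ time, which sums to $\Ot(n+d^3/\theta)$ for large $C$.
One scan of each residue class merges all progressions.

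\subsection{Medium Periods}\label{sec:medium}

We first describe a scheme for all $q>\theta^3$, and then analyze it for
$q\le d/\theta^3$.

\subsubsection*{Sweeps}
We subdivide all frames in the same way into \emph{slabs} of reference length between $d$
and $4d$. We may assume that $C_0$ has its defining property for slabs as well. A slab is
\emph{$P$-defective} if it contains a defect of $P$, possibly a virtual one. It is
\emph{$T$-defective} in a given band if $T$ has a defect within $C_0$ slabs of the facing
slab.

For each of the $\Oh(1+q/d)$ slab positions within a frame, consider the $\Oh(1)$
surrounding slabs in $Q^\Z$, together with all their copies in $P$ and $T$. A balanced tree
is a grammar for the former, and each defect in a copy adds $\Ot(1)$ symbols by path
copying. If the copies have $e$ defects in total, we get $z=\Ot(d)$ and
$L=\Ot(d+ew/\theta)$. The values $e$ sum to $\Oh(d)$, and $qd\le m$. So after
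$\Ot(n+d^3/\theta)$ time, Lemma~\ref{lem:programs}(a) provides programs of $\Ot(\theta^2)$
gates for all ranges of $\Oh(w)$ rows.

Next, we compute a transfer matrix on diagonals $\cc{-Cw}{Cw}$ for each slab of
$\AG(P,Q^\Z)$ and of $\AG(Q^\Z,T)$. Only $\Oh(d+q/d)$ of these are distinct. Every frame
$a$ of each string has a \emph{weight}. Depending on the case, it is
\begin{equation}\label{eq:weights}
 1+N(a,\eta)\qquad\text{or}\qquad 1+\max\nolimits_{\ell\ge1}N(a,\ell)/\ell,
\end{equation}
where $N(a,\ell)$ counts the defects within $\ell$ frames of $a$, and $\eta$ is fixed
below. A slab boundary inherits the weight of its frame. For each string and each power of
two, we build a balanced tree of matrix products over the slab boundaries of at most that
weight. This takes $\Ot(n)$ time.

In a band, the weight of a slab boundary is the sum of its weights in $P$ and $T$. A range
without $T$-defective slabs is a part of $\AG(P,Q^\Z)$, so it has a program of $\Ot(1)$
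gates. Using the sparsest tree that contains both of its ends, we ensure that all
intermediate cuts have weight $\Oh(\omega)$, where $\omega$ is the larger weight of the two
ends. Indeed, the tree controls the weight in $P$, and every defect of $T$ is at least as
close to one of the ends as to an intermediate cut. The same holds for a range without
$P$-defective slabs.

To \emph{sweep} an arbitrary range of slabs, we place a \emph{switch} at both ends of each
slab that is defective in both ways. We also place one at an end of any other $T$-defective
slab if the nearest defective slab on that side is $P$-defective. Between consecutive
switches, there is a single slab or one of the two kinds of defective slabs is absent. So
we have $\Ot(\theta^2)$ gates per switch, plus $\Ot(1)$ gates. We charge each switch to its
$T$-defective slab and to the $P$-defective slab that caused it. Each defect is charged
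$\Oh(1)$ times. In particular, an interval of frames with $d_P$ and $d_T$ nearby defects
contains $\Oh(\min(1+d_P,d_T))$ switches.

\subsubsection*{Processing the Chains}
Between two chains, the band is a part of the pure graph. We number its rails by
$(\upsilon-\xi)/q$. The scheme applies if the optimal alignments that we need visit a rail
in each such defect-free part. Since rails cost nothing, it then suffices to keep the
$\Oh(1+w/q)$ values on the rails after each chain, and to start the next chain from the
envelope of the corresponding cones. This never underestimates $D$, and it preserves the
costs of those alignments.

We sweep the first chain, the last chain, and every \emph{mixed} chain, that is, one with
zones of both strings. Every other chain is a single zone $U$, say of reference length
$\ell q$. Going from rail $j$ to rail $j'$ then costs $\ed(U,Q^{\ell+j'-j})$ if $U$ lies in
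$P$, and $\ed(U,Q^{\ell+j-j'})$ if $U$ lies in $T$. So the chain acts by convolution with a
convex function that depends only on $U$. We compute its values up to $w$ once, by
propagating one cone. For each string, we keep a balanced tree of the convolutions of these
functions, truncated at $w$. Convolutions commute, so any sequence of such chains is
crossed in $\Ot(1+w/q)$ time: we apply all its zones of $P$, and then all its zones of $T$.

Listing the chains and switches takes $\Ot(w)$ time per band. So do the $\Ot(1)$ gates from
row $0$ to the next switch or chain boundary, and likewise before row $m$. Every mixed
chain other than the first and the last has a switch, so all remaining work can be charged
to switches.

\begin{lemma}\label{lem:perturb}
Consider a cut within a slab of a swept chain, and a row $x_0$ above the slab. Suppose that
from row $x_0$ to the end of the slab, the strings have at most $\omega\le d/C$ defects
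within $Cw$ of the band. Here, rows above the chain count as defect-free. Then there is an
extension $D^\circ$ in the pure graph, starting at row $x_0$, such that
$|D-D^\circ|=\Oh(\omega)$ at all vertices of the cut that are within $w$ of the band and
have $D\le4w$. If $x_0$ is at least $\lambda$ rows above the slab, the cut has
$\Oh((1+\omega)(1+w/q))$ valleys.
\end{lemma}
\begin{proof}
Because of the virtual defects, $x_0$ is not above the first row of $P$ in the first chain.
The input of any other chain is an envelope of cones at rails. Such a profile is unchanged
by the pure graph, so we may indeed imagine defect-free rows above the chain.

Translate rows and columns by the offsets between positions and reference positions at the
slab. Every fragment in the considered region is then within $\Oh(\omega)$ edits of the
corresponding fragment of $Q^\Z$, so distances change by $\Oh(\omega)$. Let $D^\circ$
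extend the values of $D$ on row $x_0$. The alignments attaining the relevant values of $D$
and $D^\circ$ cost $\Oh(w)$, so they stay in the region. This proves the first claim.

For the second claim, split the band at the rails. By Lemma~\ref{lem:rail}, at every
position $i$ of a resulting interval, $D^\circ$ equals its value at some end $e$ plus
$|i-e|$. By Lemma~\ref{lem:median}, each interval contains $\Oh(1+\omega)$ valleys of $D$.
\end{proof}

The bound on the valleys holds trivially when $\omega>d/C$.

\subsubsection*{Analysis for $\theta^3<q\le d/\theta^3$}
Set $\eta=C(C_1+q^2/d)$ and use the first weights in~\eqref{eq:weights}. In this case only,
we redefine the zones as the maximal intervals of frames within $2\eta$ of a defect. Then
there are at least $\lambda$ defect-free rows around every clean frame. By
Lemma~\ref{lem:rail}, the scheme applies to all bands. The boundaries between clean frames
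and chains have constant weight. By Lemmas~\ref{lem:sparse} and~\ref{lem:perturb}, a switch
of weight $\omega$ accounts for $\Ot(\theta^2\omega w/q)$ time.

Consecutive defects in a chain are $\Oh(\eta)$ frames apart. So each switch is charged to a
defect of $P$ and a defect of $T$ that are both within $\Oh(\eta)$ frames of it. Pair each
defect counted by its weight with the charged defect of the other string. The total weight
of the switches in a band is thus at most proportional to the number of pairs of defects,
one from each string, that are within $\Oh(\eta)$ frames of each other. Each of the
$\Oh(d^2)$ pairs is this close in $\Oh(\eta)$ bands. The total time is
\[
 \Ot(\theta^2d^2\eta\cdot w/q)=\Ot\big(\theta^2(d^3/q+d^2q)\big)=\Ot(d^3/\theta).
\]

\subsection{Long Periods}\label{sec:long}

Finally, let $q>d/\theta^3$. We return to the zones of Section~\ref{sec:zones} and use the
second weights in~\eqref{eq:weights}. Set $E=d/\theta^6$. The heavy bands are the
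$\Oh(d\theta^6)$ bands of load above $E$ and the $\Oh(1)$ bands for which $J_c$ comes
within two frames of the start of $T$. The next lemma shows that the scheme of
Section~\ref{sec:medium} applies to the light bands.

\begin{lemma}
Let $\pi$ be a cheapest alignment of $P$ onto a fragment of $T$ with a given end. If
$\cost(\pi)\le k$ and $\pi$ starts in $J_c$ for a light band $c$, then $\pi$ has no long
piece.
\end{lemma}
\begin{proof}
Consider the first long piece. Suppose that it meets $\ell$ frames, has $d'$ defects, and
ends at $(x',y')$. By Lemma~\ref{lem:long}(a), $\ell\le4k$, so the piece meets no virtual
defects. Hence, its shadow starts and ends on equal or adjacent rails. Its reference
fragments $Z_P$ and $Z_T$ therefore have the same phases, and their lengths differ by $0$
or $q$. By optimality, its cost is at most this difference plus $d'$. The cost is also at
least $\ell/4\ge25d'$. So the difference is $q$, we have $d'\le q/24$, and the piece costs
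at least $q-d'$.

Let $c_0$ be the cost of the earlier pieces. We decouple them, assigning each to the cheap
side of its chain, or to $T$ if it meets no chain. The cheap side of the first chain is
$T$, because the first zone of $P$ has at least $d>E$ frames. If $\pi$ starts in column
$y$, we obtain a string $Z$ and alignments that show
\[
 \ed(P\co{0}{x'},ZZ_P)+\ed(ZZ_T,T\co{y}{y'})\le c_0+2E+d'.
\]
One of $ZZ_P$ and $ZZ_T$ is obtained from the other by removing the first $q$ letters.
Throughout the first chain, the second alignment is the reference alignment of $T$. So we
can replace $ZZ_T$ by $ZZ_P$ if we move $y$ by one period along that alignment. Moving
forwards is free, and moving backwards adds at most $E$ defects. By the triangle
inequality, we reach $(x',y')$ from row $0$ at cost at most $c_0+3E+d'<c_0+q-d'$. This
contradicts the choice of $\pi$.
\end{proof}

Call a zone \emph{large} if it has more than $E$ frames. In a light band, a chain without a
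large zone has at most $2E$ defects. By Lemma~\ref{lem:perturb}, all of its cuts have
$\Oh(E\theta^3)$ valleys. The number of its switches is at most proportional to the number
of defects on its cheap side. As the loads sum to $\Oh(d^2)$, all such chains take
$\Ot(d^2\theta^2\cdot E\theta^3)=\Ot(d^3/\theta)$ time.

Every other chain coincides with a large zone. This includes the first and the last chain.
For a large zone of $T$, we only need distances between rails, and these are symmetric in
the two strings. So it suffices to describe how to cross the large zones of $P$. There are
$\Oh(\theta^6)$ of them, with $\Oh(d)$ frames in total.

Let $\Lambda$ be a large constant. Set $\vartheta=\theta^3$,
$t_j=\vartheta^{j+2}w^{1/\Lambda}$ for $j\in\cc{0}{\Lambda}$, and
$t=\vartheta^2t_\Lambda$. We choose first $\Lambda$ and then $\eps_2$ so that every
$\poly(t)$ below is at most $\sqrt w$. We apply Corollary~\ref{cor:test} once. Here, $X$ is
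a power of $Q$ with exponent between $3$ and $\Oh(\vartheta)$, large enough for the
corollary, and $Y$ continues $X$ periodically by $Cw$ letters on both sides.

\subsubsection*{The Sparse Outcome}

\begin{lemma}\label{lem:pointwise}
If the outcome is sparse, then every cut within a slab of weight $\Oh(\vartheta)$ has
$\Oh(w/\vartheta)$ valleys.
\end{lemma}
\begin{proof}
We identify diagonals with those of the pure graph by the translation in
Lemma~\ref{lem:perturb}. Define the \emph{rate} of a diagonal $i$ as
$\|i\|=\min_x\dist(\vx{x}{i},\vx{x+q}{i})$ in the pure graph. By monotonicity, two vertices
of diagonal $i$ that are $\ell$ periods apart have distance at most $(\ell+2)\|i\|$.
Conversely, an alignment that starts on diagonal $i$ and spans one period costs at least
$\|i\|/2$.

A \emph{$j$-gap} is an interval between consecutive diagonals of rate at most $t_j$. A
diagonal of rate at most $t_\Lambda$ near the band gives an alignment of $X$ of cost at
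most $t$. As the outcome is sparse, all but $\Oh(t^2+w/t^2)=\Oh(w/\vartheta)$ diagonals of
the band lie inside a $\Lambda$-gap of length at least $t$. Fix such a diagonal, and let
$G_j$ be the length of its $j$-gap, capped at $w$. Some $j<\Lambda$ satisfies
$G_j\le w^{1/\Lambda}G_{j+1}$. Let $I$ be the part of the $(j+1)$-gap that is within $w$ of
the band, so that $|I|\ge G_{j+1}\ge t$. The intervals obtained in this way are nested or
have disjoint interiors. So it suffices to show that $I$ contains $\Oh(|I|/\vartheta)$
valleys.

Set $\ell=\lceil G_j/t_j\rceil$, and apply Lemma~\ref{lem:perturb} with a row $\ell$
periods above the slab. The bound on the weight gives
$\omega=\Oh(\vartheta\ell)=\Oh(|I|/\vartheta)$. Let $g$ be the profile of $D^\circ$ on the
cut, and let $i$ be the median valley of $D$ in $I$. By Lemma~\ref{lem:median}, it remains
to find an end $e$ of $I$ with
\begin{equation}\label{eq:goal}
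 g(e)+|i-e|-g(i)=\Oh(|I|/\vartheta).
\end{equation}

Let $\pi$ be an optimal alignment attaining $g(i)$. We claim that $\pi$ has a vertex $u$ on
a diagonal of rate $\Oh(t_j)$. This is clear if $\pi$ visits an end of the $j$-gap.
Otherwise, its last $\ell$ periods cost $\Oh(G_j+\ell t_j)=\Oh(\ell t_j)$. If $G_j=w$, this
holds because $\pi$ costs $\Oh(w)$. If $G_j<w$, it holds because of the detour along an end
of the gap. So one of these periods costs $\Oh(t_j)$, which proves the claim.

The pure graph is invariant under translation by $(q,q)$. Translating the part of $\pi$
after $u$ and using monotonicity, we get the following for every vertex $u'$ of that part:
\begin{equation}\label{eq:growth}
 D^\circ(u'+(\sigma,\sigma))\le D^\circ(u')+\Oh((1+\sigma/q)\,t_j)
 \qquad\text{for all }\sigma\ge0.
\end{equation}
Diagonals in the interior of $I$ have rate above $t_{j+1}=\vartheta t_j$, so $u$ is not on
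one of them. Let $u'$ be the last vertex of $\pi$ on an end $e$ of $I$, and suppose that
$\pi$ spans $\ell'$ further full periods. The cut meets diagonal $e$ at most
$\ell'+\Oh(1+w/q)=\ell'+\Oh(\vartheta)$ periods after $u'$. Hence,
\[
 g(e)\le D^\circ(u')+\Oh((\ell'+\vartheta)t_j)\qquad\text{and}\qquad
 g(i)\ge D^\circ(u')+\max\big(|i-e|,\ \ell't_{j+1}/2\big),
\]
where the first bound uses~\eqref{eq:growth}. Since $g(i)\le g(e)+|I|$, we obtain
$\ell't_{j+1}=\Oh(|I|+t_{j+1})=\Oh(|I|)$. The left-hand side of~\eqref{eq:goal} is thus
$\Oh((\ell'+\vartheta)t_j)=\Oh(|I|/\vartheta)$.
\end{proof}

We simply sweep the large zones. They contain $\Oh(d^2)$ switches over all bands, and their
boundaries with clean frames have constant weight. By Lemma~\ref{lem:pointwise}, a switch
of weight $\Oh(\vartheta)$ accounts for $\Ot(\theta^2w/\vartheta)$ time.

The covering argument used for the zones shows that $\Oh(d/\vartheta)$ frames have weight
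above $\vartheta$. Over all bands, such a frame of $P$ sees each defect of $T$ a constant
number of times. Such a frame of $T$ likewise sees each defect and each zone frame of $P$ a
constant number of times. So these frames contain $\Oh(d^2/\vartheta)$ switches, and each
accounts for $\Ot(\theta^2w)$ time. The total is $\Ot(d^3/\theta)$.

\subsubsection*{The Periodic Outcome}

We now have a primitive $R$ with $|R|\le t^3$ for which $X$ has $\Oh(t)$ defects. Since $q$
is much larger than $t|R|^2$, some position of $X$ and the position $q$ further are both
far from all of these defects. We can move them slightly so that the first is a seam. By
primitivity of $R$, the second is then a seam too. Repeating the alignment between them
gives a $q$-periodic alignment of $Q^\Z$ onto $R^\Z$. It has $\Oh(t)$ edits and one
\emph{distinguished seam} per period. Composing it with the reference alignments, we also
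view $P$ and $T$ as nearly periodic with respect to $R$. Below, seams refer to $R$, whereas
defects still refer to $Q$.

We will share matrices between bands, and the next lemma inserts the shortcuts of one band.
It views a sequence of matrices as a layered graph, in which moving by one position within
a layer costs~$1$.

\begin{lemma}\label{lem:shortcuts}
Let $M_1,\dots,M_r$ be $1$-Lipschitz Monge matrices with $\Oh(w)$ rows and columns, and
suppose that all products $M_{a,b}=M_{a+1}\cdots M_b$ are stored. Given $N$ weighted
shortcuts between consecutive layers and a profile $h$ on layer $0$, we can compute the
resulting profile on layer $r$ in $\Ot(w+\poly(N))$ time. If $h$ is an envelope of $N$
cones and only $N$ output values are needed, $\Ot(\poly(N))$ time suffices.
\end{lemma}
\begin{proof}
Set $M_{a,a}[i,j]=|i-j|$, and call the endpoints of the shortcuts \emph{ports}. Distances
that avoid shortcuts are entries of the $M_{a,b}$. This proves the last claim. For the
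first claim, it remains to go from $h$ to the ports and from the ports to layer $r$.

For a port $u$ in layer $a$, let $g_u(i)=M_{0,a}[i,u]$. For a port $v$ in layer $b\ge a$,
\[
 g_v(i)-g_u(i)=\min\nolimits_j\big(M_{0,a}[i,j]-M_{0,a}[i,u]+M_{a,b}[j,v]\big).
\]
Each term is monotone in $i$, so $g_v-g_u$ is first non-decreasing and then non-increasing.
Such a function is constant on an interval if and only if its two end values equal its
average there. We can test this with a sum query. So a binary search finds the next change
after any position, and a second binary search around it finds a maximum in $\Ot(1)$ time.

The maxima for all pairs of ports split layer $0$ into $\Oh(N^2)$ intervals, on each of
which all differences $g_v-g_u$ are monotone. On one such interval, sort the ports by the
total change of $g_u$. This makes the matrix $(g_u(i))_{i,u}$ Monge. The SMAWK algorithm
therefore computes $\min_i(h(i)+g_u(i))$ for all ports $u$ in $\Ot(w+N^3)$ total time.
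Next, we compute shortest paths among the ports. We reach layer $r$ by the symmetric
argument, and finally take the minimum with the product of $h$ and $M_{0,r}$.
\end{proof}

Set $B=\theta^3$ and $H=\theta^6$. We split the bands into \emph{groups} of $B$ consecutive
ones. For a group, mark each frame of $P$ that, in some band of the group, faces a frame
within $C_1$ of a defect of $T$. Each defect marks $\Oh(B)$ frames. A maximal marked
interval of at most $2H$ frames is an \emph{isolated section}. Longer marked intervals are
cut into \emph{crowded sections} of between $H$ and $2H$ frames. We only consider sections
that meet a large zone.

Each defect of $T$ comes within $\Oh(H)$ frames of the large zones in $\Oh(d)$ bands. So
there are $\Oh(d^2)$ pairs of a section and a band, and $\Oh(d^2/B)$ pairs of a section and
a group. A crowded section is marked by $\Omega(H/B)$ defects, so only $\Oh(d^2/\theta^3)$
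section--band pairs involve crowded sections.

Let $d_P$ and $d_T\ge1$ count the defects within $H$ frames of a section. The section is
\emph{tame} if $d_P,d_T\le H\theta^3$ and it is more than $H$ frames away from the ends of
its zone. A tame section spans $\poly(\theta)$ periods of $Q$, and the sweep of any
subrange has $\Ot(\poly(\theta))$ gates. So it satisfies the assumptions of
Lemma~\ref{lem:window} for $R$ with $s=\poly(t)$. We distinguish three kinds of sections.

\emph{Sections that are not tame} are swept, in $\Ot(w\theta^2)$ time per section and per
switch. Those near the end of a zone contribute $d\poly(\theta)$ sections and switches over
all bands. Any other contributes $\Oh(\min(1+d_P,d_T))=\Oh((1+d_P)d_T/(H\theta^3))$. Two
defects are within $\Oh(H)$ frames of each other in $\Oh(H)$ bands, so the products
$(1+d_P)d_T$ sum to $\Oh(d^2H)$. This gives $\Oh(d^2/\theta^3)$ sections and switches, and
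$\Ot(d^3/\theta)$ time.

\emph{Tame crowded sections} are crossed using Corollary~\ref{cor:window}, again in
$\Ot(d^3/\theta)$ total time.

\emph{Tame isolated sections} are shared within the group. On rows in or near unmarked
frames, we index the vertices of band $c$ by the reference position of their column minus
$c\bar q$. One range of $\Oh(w)$ indices serves all bands of the group. In these
coordinates, an unmarked range is the same part of $\AG(P,Q^\Z)$ in every band, so it has a
common transfer matrix.

We trim each section by $\Oh(w)$ rows, so that it lies between two seams of $P$, and give
the trimmed rows to the adjacent unmarked ranges. In Lemma~\ref{lem:window}, we choose
$y_0$ and $y_\ell$ with the same indices in all bands. Between them, we take all
distinguished seams that lie more than $10|R|^2$ before the first defect of $T$ in the
section or more than $10|R|^2$ after the last one. Changing the band within the group only
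moves whole periods from one side of these defects to the other. Thus, the multiset in
Lemma~\ref{lem:window}(a) does not change, and \emph{$M^*$ is the same in all bands of the
group}. Only the shortcuts differ, and they take $\Ot(d^2\poly(t))$ time overall.

We greedily combine up to $\theta$ consecutive tame isolated sections, together with the
adjacent unmarked ranges, into a \emph{block}. For each block, we store the matrices and
products required by Lemma~\ref{lem:shortcuts}. This takes $\Ot(w\theta^2)$ time per
section and group, which is $\Ot(d^3/\theta)$ in total. Each band then crosses a block in
$\Ot(w)$ time. The same bound holds for an unmarked range that belongs to no block.

There are $\Oh(d^2/\theta)$ crossings of full blocks. Any other block or range is adjacent
to a full block or to a section of one of the first two kinds, unless it fills its entire
zone. Entire first and last zones take $\Ot(w)$ time per band, which we can afford. For any
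other zone, the input and the output are on $\Oh(\theta^3)$ rails. If such a zone has no
section, its chain is not mixed and has been handled already. Otherwise, the last claim of
Lemma~\ref{lem:shortcuts} applies, for a total of $\Ot(d^2\poly(t))$ time.

All cases take $\Ot(n+d^3/\theta)$ time. This proves Lemma~\ref{lem:periodic}.\qed

\subsection{Putting Everything Together}

\begin{proof}[Proof of Main Theorem~\ref{thm:main}]
Set $\eps=\min(\eps_1,\eps_2)$. If $k\le C$ or $k>m/C$, the Landau--Vishkin algorithm runs
in $\Ot(nk)=\Ot(n+n/m\cdot k^2)$ time. Otherwise, we cover $T$ by $\Oh(n/m)$ fragments of
length at most $\frac54m$ that overlap by $m+k$ letters. Every $k$-error occurrence lies in
one of them.

We preprocess each fragment together with $P$ in $\Ot(m)$ time and apply
Lemma~\ref{lem:filter}. If it returns $\Oh(k)$ intervals of starts, then the ends of the
occurrences also lie in $\Oh(k)$ intervals of length $k$, and we apply Lemma~\ref{lem:few}
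to the reversed strings. If it returns a periodic instance, we reverse that instance and
apply Lemma~\ref{lem:periodic}. In both cases, we obtain the starts of all $k$-error
occurrences in the fragment in $\Ot(m+k^{3-\eps})$ time. Summing over the fragments gives
$\Ot(n+n/m\cdot k^{3-\eps})$.
\end{proof}

\end{document}
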